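# Exponential mixing and correlations of length spectra for relatively Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every torsion-free Zariski dense relatively Anosov group we prove four results: exponential mixing of its geodesic flows, higher-rank local mixing with a complete asymptotic expansion, a counting theorem with power saving for vector-valued Jordan and Cartan projections, and real analyticity of the Manhattan hypersurface and growth indicator. This gives the correlation theorem for any number of cusped length spectra, in windows that may shrink exponentially. The proofs need only a growth gap at infinity. They therefore also give exponential mixing on strongly positively recurrent rank-one locally symmetric manifolds, which may be geometrically infinite. The main tool is an exact normal form for the group in terms of one free monoid, constructed without any analysis of cusps.

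## 1. Introduction

### 1.1 Previous results

Schwartz and Sharp [SS] showed that, for two hyperbolic structures on a closed surface, the number of closed geodesics with both lengths near $t$ is asymptotic to $Ce^{Ht}t^{-3/2}$. Chow and Oh [CO] extended this to tuples of Anosov representations. Building on [BCKM], Kao and Martone [KM] found the exponent $H$ for pairs of cusped Hitchin representations, and predicted the full asymptotic. The best results known to us are the following.

* **Cusped surface groups.** Kao [Ka] proved the predicted asymptotic, without an error term. Kim, Oh and Pan [KOP] proved local mixing, with a complete expansion, for relatively Borel Anosov representations of Fuchsian groups that satisfy a peripheral root-balance condition. They state exponential mixing of the base flow as an expectation. Both papers use codings adapted to the cusps of a surface.
* **General relatively Anosov groups.** For one length function, mixing and counting are known without rates [BCZZ, KO, CZZZ]. The Manhattan hypersurface is known to be $C^1$ [KOZ, RW]. Counting in tubes is known conditionally on local mixing [ELO].
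* **Exponential rates.** Exponential mixing is known for geometrically finite rank-one manifolds, by Li–Pan [LP] and Khalil [Kh]. For Anosov groups, exponential mixing and prime orbit theorems for one length function are treated in [DMS, CS]. Complete local mixing expansions for Anosov groups are known under a Diophantine hypothesis [GLW].

We treat all relatively Anosov groups, with no condition on the peripheral subgroups and no Diophantine hypothesis.

### 1.2 Setting

Let $G$ be a connected semisimple real algebraic group. Let $\theta$ be a nonempty set of simple restricted roots, invariant under the opposition involution $\iota$. Let $\kappa_\theta,\lambda_\theta:G\to\mathfrak a_\theta$ be the partial Cartan and Jordan projections.

Throughout, $\Gamma<G$ is **torsion-free, Zariski dense and $\theta$-transverse**. Transversality means that each $\alpha\in\theta$ tends to infinity on the Cartan projections of $\Gamma$, and that distinct points of the limit set $\Lambda\subset G/P_\theta$ are transverse. Then $\Gamma$ acts as a convergence group on a compact metric space $(M,d)$, where $M=\Gamma\sqcup\Lambda$ (see §2). The group is *relatively Anosov* if it is relatively hyperbolic and $\Lambda$ is equivariantly homeomorphic to its Bowditch boundary.

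Fix a linear surjection $\pi:\mathfrak a_\theta\to E$ with $\dim E=r\ge1$, and put $\kappa=\pi\kappa_\theta$ and $\lambda=\pi\lambda_\theta$. For $\psi\in E^*$ and $Y\subset\Gamma$, let
$$\delta_\psi(Y)=\inf\Big\{s>0:\sum_{\gamma\in Y}e^{-s\psi(\kappa(\gamma))}<\infty\Big\}.$$
The *Manhattan hypersurface* is $\mathcal M=\{\psi:\delta_\psi(\Gamma)=1\}$.

**Definition 1.1.** A form $\psi\in\mathcal M$ is *admissible* if it has the following two properties.

1. *Positivity.* There are $c,C>0$ with $\psi(\kappa(\gamma))\ge c\|\kappa_\theta(\gamma)\|-C$ on $\Gamma$.
2. *Gap at infinity.* There are $\epsilon>0$ and $\mathcal E\subset\Gamma$ with $\delta_\psi(\mathcal E)<1$ such that each $\gamma\in\Gamma$ admits a *chain* $e=g_0,\dots,g_n=\gamma$ satisfying
$$g_{i-1}^{-1}g_i\in\mathcal E,\qquad d(g_j^{-1}g_i,\,g_j^{-1}g_k)\ge\epsilon\quad(i<j<k).$$

Condition 2 is modelled on the critical gap at infinity of [ST, We]. **If $\Gamma$ is relatively Anosov, every $\psi\in\mathcal M$ is admissible** (Lemma 2.2).

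Fix a sufficiently small $\epsilon_*>0$. Let $[\Gamma]$ be the set of primitive loxodromic conjugacy classes having a representative whose fixed points satisfy $d(\gamma^-,\gamma^+)\ge\epsilon_*$. These correspond to the closed orbits meeting a fixed large compact set. For relatively Anosov groups, $[\Gamma]$ consists of all primitive loxodromic classes.

### 1.3 Results

**Theorem A (analyticity).** Near each admissible $\psi$, the set $\mathcal M$ is a real analytic hypersurface with definite second fundamental form. It has a normal vector $\mathbf u=\mathbf u_\psi\in E$ with $\psi(\mathbf u)=1$.

Suppose that $\Gamma$ is relatively Anosov and $\mathcal M\neq\emptyset$, and let $\mathcal K\subset E$ be the image of the limit cone. Then $\psi\mapsto\mathbb R_+\mathbf u_\psi$ is an analytic diffeomorphism from $\mathcal M$ onto the set of rays in $\operatorname{int}\mathcal K$. The $\theta$-growth indicator is real analytic on the interior of the limit cone.

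Now fix an admissible $\psi$. Write $x\in E$ as $x=t\mathbf u+y$, where $t=\psi(x)$ and $y\in\ker\psi$, and use Lebesgue measure $dt\,dy$.

**Theorem B (counting with power saving).** There are $\epsilon>0$ and real analytic functions $\mathsf h_\kappa,\mathsf h_\lambda$ on $E$ with the following property. For each $R$, as $t\to\infty$, uniformly in $y$ and in convex sets $X\subset B(x,R)$,
$$\#\{\gamma\in\Gamma:\kappa(\gamma)\in X\}=\int_X\mathsf h_\kappa+O(e^{(1-\epsilon)t}),$$
$$\#\{[\gamma]\in[\Gamma]:\lambda(\gamma)\in X\}=\int_X\frac{\mathsf h_\lambda}{\psi}+O(e^{(1-\epsilon)t}).$$
There is a positive definite quadratic form $Q$ on $\ker\psi$ such that each of the two densities satisfies, with its own constant $c>0$,
$$\mathsf h(t\mathbf u+y)=e^tt^{-\frac{r-1}2}\big(c\,e^{-Q(y)/2t}+O(t^{-1/2})\big)$$
uniformly in $y$. For bounded $y$ there is a complete expansion
$$\mathsf h(t\mathbf u+y)\sim e^tt^{-\frac{r-1}2}\big(c+c_1(y)t^{-1}+c_2(y)t^{-2}+\cdots\big),$$
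where the $c_j$ are polynomials. If $r=1$, then $\mathsf h_\kappa=ce^t$ and $\mathsf h_\lambda=e^t$.

Let $\Lambda^{(2)}$ be the set of pairs of distinct limit points. Let $\Omega=\Gamma\backslash(\Lambda^{(2)}\times E)$ be the flow space, with its translation action of $E$ and the Bowen–Margulis–Sullivan measure $\mathsf m$ of $\psi$ (see §7.2).

**Theorem C (mixing).** Let $F_1,F_2$ be compactly supported Lipschitz functions on $\Omega$, and put $\operatorname{Cor}(x)=\int F_1(\omega)F_2(\omega+x)\,d\mathsf m$. There is $c>0$, independent of $F_1,F_2$, such that uniformly in $y$,
$$t^{\frac{r-1}2}\operatorname{Cor}(t\mathbf u+y)=c\,e^{-Q(y)/2t}\,\mathsf m(F_1)\mathsf m(F_2)+O(t^{-1/2}).$$
For fixed $y$, the left side has a complete asymptotic expansion in powers of $t^{-1}$. If $r=1$, then $\mathsf m$ is finite and
$$\operatorname{Cor}(t\mathbf u)=\frac{\mathsf m(F_1)\mathsf m(F_2)}{\mathsf m(\Omega)}+O(e^{-\epsilon t}),$$
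with $\epsilon>0$ independent of $F_1,F_2$.

**Corollary D.**

1. Let $\rho_1,\dots,\rho_r$ be faithful Zariski dense relatively Anosov representations of one torsion-free relatively hyperbolic pair into connected centre-free simple groups. Assume that no two differ by an isomorphism of the targets. Let $\ell_i=\phi_i\lambda_{\theta_i}\rho_i$, with $\phi_i$ positive on the limit cone of $\rho_i$. For each $(m_i)$ in the interior of the joint limit cone, there is $H>0$ such that for all $\epsilon_i>0$,
$$\#\{[\gamma]:0\le\ell_i(\gamma)-m_it\le\epsilon_i\ \ \forall i\}\sim\frac{e^{Ht}}{t^{(r+1)/2}}\Big(C_0+\frac{C_1}t+\cdots\Big),\qquad C_0>0.$$
For some $\epsilon>0$, the leading asymptotic is uniform in $e^{-\epsilon t}\le\epsilon_i\le1$.
2. Let $\Gamma$ be relatively Anosov, and let $\phi\in\mathfrak a_\theta^*$ have finite critical exponent $\delta$. Then
$$\#\{[\gamma]:\phi\lambda_\theta(\gamma)\le T\}=\operatorname{li}(e^{\delta T})+O(e^{(\delta-\epsilon)T}),$$
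$$\#\{\gamma:\phi\kappa_\theta(\gamma)\le T\}=ce^{\delta T}+O(e^{(\delta-\epsilon)T}).$$
3. Let $G$ have rank one and let $\Gamma$ be strongly positively recurrent in the sense of [ST]. Then the geodesic flow is exponentially mixing for $\mathsf m$, and the formulas in part 2 hold for $\Gamma$ and $[\Gamma]$.

Cusped Hitchin representations, viewed in their Zariski closures [Sam], are examples for part 1.

### 1.4 Method

Section 3 builds one open flow box whose first return map is a full shift. This is a two-sided version, for convergence groups, of the nice sets of complex dynamics [RL]. Section 4 shows that everything avoiding the box has smaller growth, by an argument in the spirit of growth tightness [ACT, Ya].

Section 5 runs Dolgopyat's method [Do] for all frequencies in $E^*$ at once. It uses a frequency-dependent scale, an idea also found in [TZ]. Sections 6 and 7 follow the pattern of [PS, An], and use the relation between mixing and orbit equidistribution from [Ro].

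## 2. Preliminaries

The letters $c,C,\epsilon$ denote positive constants that may change from line to line.

### 2.1 Linear algebra

We use the Tits representations; see [BQ, Chapter 6] and [CZZ1]. For $\alpha\in\theta$ there is an irreducible proximal representation $(\rho_\alpha,V_\alpha)$ whose highest weight $\chi_\alpha$ is a multiple of the fundamental weight. Its next weight is $\chi_\alpha-\alpha$. Choose an inner product that is invariant under the maximal compact subgroup and makes the weight spaces orthogonal.

The $\chi_\alpha$ are coordinates on $\mathfrak a_\theta$. Given real quantities $\varphi_\alpha$, we write $\varphi\in E$ for the image under $\pi$ of the vector with these coordinates. For $b\in E^*$, write $b\circ\pi=\sum b_\alpha\chi_\alpha$. Put
$$\kappa_\alpha(g)=\log\|\rho_\alpha(g)\|,\quad |g|=\sum_\alpha\kappa_\alpha(g),\quad D_\alpha(g)=\frac{\|\wedge^2\rho_\alpha(g)\|}{\|\rho_\alpha(g)\|^2},\quad \bar D=\sum_\alpha D_\alpha.$$
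Then $-\log D_\alpha(g)$ is the value of $\alpha$ on the Cartan projection of $g$. Hence $\bar D(g)=\bar D(g^{-1})\to0$ as $g\to\infty$ in $\Gamma$. Since $\det\rho_\alpha=1$, we have
$$D_\alpha(gh)\ge e^{-C|g|}D_\alpha(h).\tag{2.1}$$
In particular $|\cdot|$ is proper on $\Gamma$.

A flag $\xi$ equivariantly determines a line in $V_\alpha$ and a line in $V_\alpha^*$. Let $\mathbf v_\xi$ and $\mathbf f_\xi$ be unit vectors in these lines. Two flags $\eta,\xi$ are transverse exactly when $\mathbf f_\eta(\mathbf v_\xi)\neq0$ for every $\alpha$. In that case put $\mathsf G_\alpha(\eta,\xi)=\log|\mathbf f_\eta(\mathbf v_\xi)|$.

For $g\in\Gamma$ and $\xi\in\Lambda$, define
$$\Theta^\alpha_g=\rho_\alpha(g)\rho_\alpha(g)^*/\|\rho_\alpha(g)\|^2,\qquad \Theta^\alpha_\xi=\mathbf v_\xi\mathbf v_\xi^*.$$
Put $d_\alpha(y,y')=\|\Theta^\alpha_y-\Theta^\alpha_{y'}\|$ and $d=\max_\alpha d_\alpha$. This separates the points of $\Gamma$, because an element acting orthogonally on $V_\alpha$ has finite order. It makes $M$ a compact metric space in which the points of $\Gamma$ are isolated. On $\Lambda$ it is bi-Lipschitz to a Riemannian metric.

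By the Cartan decomposition, if $g_n\to\xi\in\Lambda$ and $g_n^{-1}\to\eta$, then up to signs
$$\rho_\alpha(g_n)/\|\rho_\alpha(g_n)\|\to\mathbf v_\xi\otimes\mathbf f_\eta.\tag{2.2}$$
Define a continuous cocycle on $M$ by
$$\sigma_\alpha(g,y)=\tfrac12\log\|\rho_\alpha(g)\Theta_y^\alpha\rho_\alpha(g)^*\|.$$
On $\Lambda$ it is the Iwasawa cocycle. For $h\in\Gamma$ we have $\sigma(g,h)=\kappa(gh)-\kappa(h)$.

**Lemma 2.1.** Fix $\epsilon>0$. Uniformly for $g\in\Gamma$ and $y,y'\in M$ at distance at least $\epsilon$ from $g^{-1}$:

* (a) $\sigma_\alpha(g,y)=\kappa_\alpha(g)+O(1)$;
* (b) $|\sigma_\alpha(g,y)-\sigma_\alpha(g,y')|\ll d_\alpha(y,y')$;
* (c) $d_\alpha(gy,gy')\ll D_\alpha(g)d_\alpha(y,y')$, and $d(gy,g)\ll\bar D(g)$;
* (d) if $y=h\in\Gamma$, then $\kappa_\alpha(gh)=\kappa_\alpha(g)+\kappa_\alpha(h)+O(1)$ and $D_\alpha(gh)\ll D_\alpha(g)D_\alpha(h)$.

*Proof.* Part (a) follows from (2.2) and compactness, because $\mathbf f_\eta\Theta_y^\alpha\mathbf f_\eta^*>0$ whenever $y\ne\eta$. Parts (b) and (d) follow from (a).

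For (c), consider the map $L:\Theta\mapsto\rho_\alpha(g)\Theta\rho_\alpha(g)^*$ on symmetric matrices. The ratio of its two largest singular values is $D_\alpha(g)$. By (a), $\|L\Theta_y\|\gg\|L\|$, and likewise for $y'$. Now use $\|L\Theta_y\wedge L\Theta_{y'}\|\le\|\wedge^2L\|\,\|\Theta_y\wedge\Theta_{y'}\|$. The second estimate in (c) is the case $y'=e$. ∎

Part (c) is the convergence property. We also use the following standard facts about non-elementary convergence groups.

* $\Lambda$ is uncountable and $\Gamma$ acts minimally on it.
* An element of infinite order fixes at most two points.
* If loxodromic elements $\gamma_n\to\infty$ satisfy $d(\gamma_n^-,\gamma_n^+)\ge\epsilon$, then $d(\gamma_n^{\pm1},\gamma_n^\pm)\to0$.

Consequently, loxodromic elements with $d(\gamma^-,\gamma^+)\ge\epsilon$ satisfy
$$\lambda_\alpha(\gamma)=\sigma_\alpha(\gamma,\gamma^+)=\kappa_\alpha(\gamma)+O_\epsilon(1).\tag{2.3}$$

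### 2.2 Examples of admissible forms

**Lemma 2.2.** Every $\psi\in\mathcal M$ is admissible if $\Gamma$ is relatively Anosov, or if $G$ has rank one and $\Gamma$ is strongly positively recurrent. In the first case, $[\Gamma]$ contains every primitive loxodromic class.

*Proof.* In both cases $M$ is the closure of an orbit in the compactification of a proper Gromov hyperbolic space. This is the Groves–Manning cusped space in the first case, and the symmetric space in the second. By compactness, distinct $g,h\in\Gamma$ with bounded Gromov product at $e$ satisfy $d(g,h)\ge\epsilon$. So distinct orbit points that follow a geodesic in order, within bounded distance, satisfy the inequality in Definition 1.1(2).

Let $\Gamma$ be relatively Anosov. Canary, Zhang and Zimmer [CZZ2] prove that a form with finite exponent is positive on the limit cone minus $0$, and that each peripheral subgroup has strictly smaller exponent. The first statement gives positivity.

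For the gap, list the vertices in $\Gamma$ on a geodesic from $e$ to $\gamma$ in the cusped space. Consecutive vertices differ by a generator or by an element of one of finitely many peripheral subgroups. Let $\mathcal E$ consist of these elements. Finally, a geodesic from $\gamma^-$ to $\gamma^+$ cannot stay in a horoball, so it meets $\Gamma$. This proves the assertion about $[\Gamma]$.

In rank one, strong positive recurrence gives a compact set $K$ such that
$$\mathcal E=\{\gamma:\ [p,\gamma q]\cap\Gamma K\subset K\cup\gamma K\text{ for some }p,q\in K\}$$
has smaller exponent than $\Gamma$. Take $o\in K$ and follow $[o,\gamma o]$. Given $g_i\ne\gamma$, let $p_i$ be the last point of the segment in $g_iK$. If $p_i=\gamma o$, put $g_{i+1}=\gamma$. Otherwise, among the translates of $K$ meeting $(p_i,\gamma o]$, let $g_{i+1}K$ be one that meets $[p_i,\gamma o]$ first. This gives a chain. ∎

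From now on $\psi$ is admissible, and $\ell=\psi\circ\kappa$.

## 3. A Markov rectangle and a normal form

Choose $(x^-,x^+)\in\Lambda^{(2)}$ with trivial stabilizer; only countably many pairs fail this. Let $N^\pm$ be the closed balls of radius $d(x^-,x^+)/3$ about $x^\pm$. We assume $\epsilon_*\le d(N^-,N^+)$. Put $\vartheta=1/10$ and
$$T=\{g:\ g\in N^+,\ g^{-1}\in N^-,\ gN^+\subset N^+,\ g^{-1}N^-\subset N^-,\ |g|\ge L\}.$$
By Lemma 2.1, we can fix $L\geq 1$ so large that the following holds. The set $T$ is a semigroup. For $g\in T$, the maps $g|_{N^+}$ and $g^{-1}|_{N^-}$ are $\vartheta$-Lipschitz. For $g\in T$ and $h\in T\cup\{e\}$,
$$|gh|,\,|hg|\ge|h|+1,\qquad D_\alpha(gh),\,D_\alpha(hg)\le\vartheta D_\alpha(h).\tag{3.1}$$

We let $\Gamma$ act diagonally on $M^2$.

**Proposition 3.1.** There are arbitrarily small open neighbourhoods $U=U^-\times U^+$ of $(x^-,x^+)$ such that the monoid
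$$S=\{e\}\cup\{g\in T:\ gU^+\subset U^+,\ g^{-1}U^-\subset U^-\}$$
satisfies
$$gU\cap U\ne\emptyset\ \Longrightarrow\ g\in S\cup S^{-1}.\tag{3.2}$$

*Proof.* Let $B_j^\pm$ be the open ball of radius $j\tau$ about $x^\pm$, and put $B_j=B_j^-\times B_j^+$. We first show that for small $\tau$,
$$g\ne e,\quad gB_3\cap B_3\ne\emptyset\ \Longrightarrow\ g\in T\cup T^{-1}.\tag{3.3}$$
Otherwise take counterexamples $g_n$ with $\tau_n\to0$. The stabilizer of $(x^-,x^+)$ is trivial, so $g_n\to\infty$. Pass to a subsequence with $g_n\to\xi$ and $g_n^{-1}\to\eta$. By the convergence property, each of $x^\pm$ that differs from $\eta$ equals $\xi$. Thus $\{\eta,\xi\}=\{x^-,x^+\}$. Hence $g_n\in T\cup T^{-1}$ for large $n$, a contradiction.

Let $T_0$ be the monoid consisting of $e$ and those $g\in T$ with $gB_3^+\subset B_3^+$ and $g^{-1}B_3^-\subset B_3^-$. Make $T_0$ a graph by joining $g$ and $h$ when $gB_1^+$ meets $hB_1^+$.

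*Claim.* If $\mathcal C\subset T_0$ is finite and connected, and $g_0$ minimizes $|\cdot|$ on $\mathcal C$, then
$$\bigcup_{h\in\mathcal C}hB_1^+\subset g_0B_2^+.$$

We argue by induction on $\#\mathcal C$. Take a component of $\mathcal C\setminus\{g_0\}$, with minimizer $g_1$. The union over this component lies in $g_1B_2^+$ and meets $g_0B_1^+$. Also $x^-\in g_0B_3^-\cap g_1B_3^-$. By (3.3), $k=g_0^{-1}g_1$ lies in $T\cup T^{-1}$. Minimality of $|g_0|$ and (3.1) force $k\in T$. So $kB_2^+$ has diameter at most $4\vartheta\tau<\tau$ and meets $B_1^+$. It is therefore contained in $B_2^+$, which proves the claim.

Let $U^+$ be the union of the sets $hB_1^+$ over the component of $e$. By the claim, $B_1^+\subset U^+\subset B_2^+$. Left multiplication by an element of $T_0$ preserves connectedness. Hence, for $g\in T_0$, if $gU^+$ meets $U^+$ then $gU^+\subset U^+$. Define $U^-$ in the same way, using $T_0^{-1}$ and $B_1^-$.

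Suppose that $g\neq e$ and $gU\cap U\ne\emptyset$. By (3.3) we may assume $g\in T$. The set $gB_3^+$ meets $B_2^+$ and has diameter at most $6\vartheta\tau<\tau$, so it lies in $B_3^+$. Likewise $g^{-1}B_3^-\subset B_3^-$. Thus $g\in T_0$, and so $g\in S$. ∎

Let $\mathcal A$ be the set of elements of $S\setminus\{e\}$ that are not products of two such elements. We call them *letters*. By (3.1), they generate $S$.

Order $\Gamma$ by declaring $g\le h$ when $g^{-1}h\in S$. Define the *itinerary* of $(y,z)\in M^2$ by
$$I(y,z)=\{g:(y,z)\in gU\}.$$
By (3.2), it is totally ordered. It is also order-convex: if $g\le k\le h$ with $g,h\in I(y,z)$, then $y\in gU^-\subset kU^-$ and $z\in hU^+\subset kU^+$.

Put
$$\mathcal P^{-1}=(\Gamma\cap U^-)\setminus\bigcup_{a\in\mathcal A}a^{-1}U^-,\qquad \mathcal Q=(\Gamma\cap U^+)\setminus\bigcup_{a\in\mathcal A}aU^+,$$
and $\mathcal R=\{\gamma:I(e,\gamma)=\emptyset\}$.

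**Proposition 3.2.**

* (a) $S$ is the free monoid on $\mathcal A$.
* (b) Multiplication is a bijection $\mathcal P\times S\times\mathcal Q\to\Gamma\setminus\mathcal R$.
* (c) Loxodromic conjugacy classes with $I(\gamma^-,\gamma^+)\neq\emptyset$ correspond bijectively to nonempty cyclic words $w$ with $(w^-,w^+)\in U$. Primitive classes correspond to primitive words.
* (d) $\Gamma=FSF$ for a finite set $F$. In particular, $S$ is Zariski dense and $\delta_\psi(S)=1$.

*Proof.* (a) The left divisors of $w\in S$ lie in $I(x^-,wx^+)$, so they are comparable. Hence the first letter of $w$ is unique. Cancel it and repeat.

(b) For $g\in I(e,\gamma)$, Lemma 2.1(d) gives $|g|\le|\gamma|+C$. So this itinerary is finite. For a factorization $\gamma=pwq$ with $w\in S$, the conditions $p\in\mathcal P$ and $q\in\mathcal Q$ together say exactly that $p$ and $pw$ are its first and last elements.

(c) Let $g\in I=I(\gamma^-,\gamma^+)$. Then $w=g^{-1}\gamma g$ lies in $S\cup S^{-1}$ by (3.2). It lies in $S$ because its attracting point is in $U^+$. The set $I$ is $\gamma$-invariant and order-convex, and its intervals are finite. So it consists of the elements $\gamma^kgu$, where $k\in\mathbb Z$ and $u$ is a prefix of $w$. The conjugates of $\gamma$ with fixed pair in $U$ are therefore exactly the cyclic rotations of $w$. A root of $\gamma$ has the same itinerary, which gives the last assertion.

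(d) Suppose that $\gamma_n\to\xi\in\Lambda$ and $\gamma_n^{-1}\to\eta$. By minimality, choose $p,q$ with $p\xi\in U^+$ and $q^{-1}\eta\in U^-$. For large $n$, the element $g_n=p\gamma_nq$ lies in $U^+$ and satisfies $(x^-,g_nx^+)\in U\cap g_nU$. So $g_n\in S$. Compactness of $M^2$ now gives $F$. Zariski density follows because $G$ is irreducible. ∎

We write $n(w)$ for the number of letters of $w\in S$.

## 4. Exponential tails

Call $Y\subset\Gamma$ *thin* if there is no sequence of factorizations
$$\gamma_n=g_nh_n\in Y,\qquad g_n^{-1}\to x^-,\qquad h_n\to x^+.\tag{4.1}$$
Equivalently, some neighbourhood $O$ of $(x^-,x^+)$ contains no pair $(g^{-1},h)$ with $gh\in Y$.

Given (4.1), Lemma 2.1 shows that $\gamma_n\to\infty$, $d(\gamma_n,g_n)\to0$ and $d(\gamma_n^{-1},h_n^{-1})\to0$. A second application gives
$$\inf_n d(y_n,\gamma_n)>0\Rightarrow g_n^{-1}y_n\to x^-,\qquad \inf_n d(z_n,\gamma_n^{-1})>0\Rightarrow h_nz_n\to x^+.\tag{4.2}$$

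**Lemma 4.1.** The following sets are thin:

* $\mathcal A$, $\mathcal P$, $\mathcal Q$ and $\mathcal R$;
* the set of $w\in S\setminus\{e\}$ with $(w^-,w^+)\notin U$;
* the set of loxodromic $\gamma$ with $d(\gamma^-,\gamma^+)\ge\epsilon_*$ and $I(\gamma^-,\gamma^+)=\emptyset$.

*Proof.* For $\mathcal R$ this is the definition. In the other cases assume (4.1) and take $n$ large. For the last set, apply (4.2) with $y_n=\gamma_n^-$ and $z_n=\gamma_n^+$. This gives $g_n\in I(\gamma_n^-,\gamma_n^+)$, a contradiction.

If $\gamma_n\in\mathcal Q$, then (4.2) gives $(x^-,\gamma_n)\in U\cap g_nU$. Since $g_n^{-1}\in N^-$, it follows that $g_n\in S\setminus\{e\}$. But $\gamma_n\in g_nU^+$, contradicting the definition of $\mathcal Q$. The case of $\mathcal P$ is symmetric.

If $\gamma_n\in S$, the same argument with the pair $(x^-,\gamma_nx^+)$ gives $g_n\in S\setminus\{e\}$. Symmetrically, $h_n\in S\setminus\{e\}$. So $\gamma_n$ is not a letter. Moreover $h_nN^+\subset U^+$, so $\gamma_n^+\in g_nU^+\subset U^+$. Likewise $\gamma_n^-\in U^-$. ∎

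**Proposition 4.2.** Every thin set $Y$ satisfies $\delta_\psi(Y)<1$.

*Proof. Step 1: $\sum_Ye^{-\ell}<\infty$.* Take $O$ as above. By Proposition 3.1, choose a rectangle $U'$ with closure in $O$. Let $S',\mathcal A',F'$ be the corresponding monoid, alphabet and finite set. For $s>1$, freeness and Lemma 2.1(d) give
$$\sum_{n\geq 0}\Big(e^{-sC}\sum_{a\in\mathcal A'}e^{-s\ell(a)}\Big)^n\le\sum_{w\in S'}e^{-s\ell(w)}<\infty.$$
Letting $s\downarrow1$ gives $\sum_{\mathcal A'}e^{-\ell}\le e^C$.

Write each $\gamma\in Y$ as $pwq$, with $p,q\in F'$ and $w\in S'$. It suffices to show that $w$ has boundedly many letters. If not, there are fixed $p,q$ and elements $pu_nv_nq\in Y$ with $u_n,v_n\to\infty$ in $S'$. The pair $((pu_n)^{-1},v_nq)$ is asymptotic to $(u_n^{-1}x^-,v_nx^+)\in U'$. So it eventually lies in $O$, a contradiction.

*Step 2: subchains.* Fix a chain $(k_i)$ for each $\gamma\in Y$. Let $Y'$ be the set of all resulting elements $k_i^{-1}k_j$ with $i<j$. We claim that $Y'$ is thin.

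Let $\gamma'=k_i^{-1}k_j\ne e$. Write $\gamma=y^{-1}\gamma'z$, where $y=k_i^{-1}$ and $z=k_j^{-1}\gamma$. The distances $d(y,\gamma')$ and $d(z,\gamma'^{-1})$ are bounded below, by the chain condition or because $e$ is isolated. So (4.2) turns a sequence (4.1) for $Y'$ into the sequence $(y_n^{-1}g_n)(h_nz_n)$ for $Y$. This proves the claim. By Step 1, $\sum_{Y'}e^{-\ell}<\infty$.

*Step 3: the gap.* Let $F_t=\{g:|g|<t\}$, a finite set. Cut each chain greedily, ending a block as soon as its product leaves $F_t$. The final remainder lies in $F_t$, and all other blocks lie in
$$Y_t=(Y'\setminus F_t)\cap F_t\mathcal E.$$
By Lemma 2.1(d), $\ell(\gamma)\ge\sum(\ell(\text{block})-C)$, with $C$ independent of $t$.

By Step 2 we can fix $t$ with $e^C\sum_{Y_t}e^{-\ell}<1$. Also $\delta_\psi(Y_t)\le\delta_\psi(\mathcal E)<1$. Dominated convergence therefore gives $s<1$ with $e^C\sum_{Y_t}e^{-s\ell}<1$. Summing a geometric series gives $\sum_Ye^{-s\ell}<\infty$. ∎

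By positivity, for thin $Y$ the series $\sum_Ye^{-z(\kappa(\gamma))}$ converges absolutely and uniformly in a *tube* $\{z\in E^*_{\mathbb C}:|\operatorname{Re}z-\psi|<\epsilon\}$.

## 5. Transfer operators

Let $\Sigma=\mathcal A^{\mathbb N}$, with cylinders $[u]$ for $u\in S$. Give it the metric $\vartheta^{n(\xi\wedge\xi')}$, where $\xi\wedge\xi'$ is the longest common prefix. When evaluating $\sigma$, we identify $a_1a_2\cdots$ with $\lim a_1\cdots a_nx^+\in\Lambda$. Lemma 2.1 gives
$$|\sigma_\alpha(w,uy)-\sigma_\alpha(w,uy')|\ll D_\alpha(u)\le\vartheta^{n(u)}\tag{5.1}$$
for $w\in S\cup\mathcal P$, $u\in S$ and $y,y'\in N^+$.

By §4, the operators
$$\mathcal L_zf(\xi)=\sum_{a\in\mathcal A}e^{-z(\sigma(a,\xi))}f(a\xi)$$
on bounded Lipschitz functions depend holomorphically on $z$ in a tube. We use the following standard facts for summable Lipschitz potentials on a full shift [MU, AD, Sar, KK].

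**(T1)** For real $z$, the operator $\mathcal L_z$ has a simple leading eigenvalue $e^{P(z)}$ and a spectral gap. The eigenfunction $\phi=\lim e^{-nP}\mathcal L_z^n1$ is bounded away from $0$ and $\infty$. The invariant Gibbs probability $\mu$ satisfies $\mu[w]\asymp e^{-z(\kappa(w))-n(w)P(z)}$. The function $P$ is convex, and $-dP$ is the $\mu$-mean of $a\xi\mapsto\sigma(a,\xi)$. For complex $z$ near $\psi$,
$$\mathcal L_z^n=e^{nP(z)}\Pi_z+O(e^{n(P(\psi)-c)}),$$
with $P$ and $\Pi$ holomorphic.

**(T2)** Let $b\in E^*$. Suppose that $d^2P_\psi(b,b)=0$, or that $\mathcal L_{\psi+ib}$ has spectral radius at least $e^{P(\psi)}$. Then there are a Lipschitz $g:\Sigma\to S^1$ and a constant $\omega$ with $e^{-ib(\sigma(a,\xi))}g(a\xi)=\omega g(\xi)$ for all $a,\xi$.

We have $\sum_{\mathcal A^n}e^{-s\ell}\asymp e^{nP(s\psi)}$, $\delta_\psi(S)=1$ and $\ell(w)\ge c\,n(w)-C$. Hence
$$P(\psi)=0,\qquad \partial_sP(s\psi)|_{s=1}<0.\tag{5.2}$$

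### 5.1 Non-integrability at every scale

Put $|b|_u=\sum_\alpha|b_\alpha|D_\alpha(u)$ and
$$\nabla(w,w';\xi,\xi')=\sigma(w,\xi)-\sigma(w,\xi')-\sigma(w',\xi)+\sigma(w',\xi').$$
By (5.1), $|b(\nabla)|\ll|b|_u$ for $\xi,\xi'\in[u]$. The next lemma is a uniform converse.

**Lemma 5.1.** There are $c_1>0$ and a finite set $S_0\subset S$ with the following property. For every large $m$ there is a finite set $\mathcal B\subset\mathcal A^m$ such that, for all $u\in S\setminus S_0$ and $b\in E^*$, some $w,w',v,v'\in\mathcal B$ satisfy
$$|b(\nabla(w,w';\xi,\xi'))|\ge c_1|b|_u\qquad\text{for all }\xi\in[uv],\ \xi'\in[uv'].$$

*Proof.* Fix a letter $a_0$, with attracting point $\xi_0$ and repelling point $\eta_0$. For $\eta_1,\eta_2\in S^{-1}\eta_0$ and $\xi_1,\xi_2\in S\xi_0$, put
$$\Delta_u=\mathsf G(\eta_1,u\xi_1)-\mathsf G(\eta_1,u\xi_2)-\mathsf G(\eta_2,u\xi_1)+\mathsf G(\eta_2,u\xi_2).$$

*Step 1.* We claim that there are $c_1$, $S_0$ and finitely many such quadruples with this property: for all $u\notin S_0$ and all $b$, one of the quadruples has $|b(\Delta_u)|\ge2c_1|b|_u$.

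If not, a diagonal argument gives $u_n\to\infty$ and $b_n$ with $|b_n|_{u_n}=1$ and $b_n(\Delta_{u_n})\to0$ for every quadruple. Take Cartan decompositions $u_n=k_n\exp(H_n)l_n$. After passing to a subsequence, $k_n\to k$, $l_n\to l$, and
$$b_{n,\alpha}D_\alpha(u_n)\to\beta_\alpha,\qquad\frac{\rho_\alpha(u_n)}{\|\rho_\alpha(u_n)\|}\to A_\alpha,\qquad\frac{\wedge^2\rho_\alpha(u_n)}{\|\wedge^2\rho_\alpha(u_n)\|}\to B_\alpha,$$
with $\sum|\beta_\alpha|=1$.

Write $\mathbf f_i=\mathbf f_{\eta_i}$, $\mathbf v_i=\mathbf v_{\xi_i}$ and $\rho=\rho_\alpha(u_n)$. The $\alpha$-coordinate of $\Delta_{u_n}$ is
$$\log\Big|1+\frac{(\mathbf f_1\wedge\mathbf f_2)(\rho\mathbf v_1\wedge\rho\mathbf v_2)}{\mathbf f_1(\rho\mathbf v_2)\,\mathbf f_2(\rho\mathbf v_1)}\Big|.$$
Passing to the limit gives
$$\sum_\alpha\beta_\alpha\frac{(\mathbf f_1\wedge\mathbf f_2)(B_\alpha(\mathbf v_1\wedge\mathbf v_2))}{\mathbf f_1(A_\alpha\mathbf v_2)\,\mathbf f_2(A_\alpha\mathbf v_1)}=0.\tag{5.3}$$
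The denominators are nonzero by (2.2) and transversality. The left side is rational in $(\xi_1,\xi_2)$, and $S$ is Zariski dense. So (5.3) holds for all flags $\xi_1,\xi_2$ at which the denominators are nonzero.

Fix $\alpha\in\theta$ and $0\ne X\in\mathfrak g_{-\alpha}$. Let $o$ be the base flag, so that $\mathbf v_o$ is a highest weight vector. Take $\xi_1=l^{-1}\exp(X)o$ and $\xi_2=l^{-1}o$. The denominators remain nonzero, because $\exp(X)\mathbf v_o$ has highest weight component $\mathbf v_o$.

By $\mathfrak{sl}_2$-theory, $X\mathbf v_o=0$ in $V_{\alpha'}$ for $\alpha'\ne\alpha$, while $X\mathbf v_o\ne0$ in $V_\alpha$. So only the $\alpha$-term of (5.3) survives. In $\wedge^2V_\alpha$, the vector $\exp(X)\mathbf v_o\wedge\mathbf v_o$ has the nonzero component $X\mathbf v_o\wedge\mathbf v_o$ of weight $2\chi_\alpha-\alpha$. On that weight space $\wedge^2\rho_\alpha(\exp H_n)$ acts by its operator norm. Hence $B_\alpha(\mathbf v_1\wedge\mathbf v_2)\ne0$.

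By irreducibility and Zariski density, the forms $\mathbf f_\eta$ with $\eta\in S^{-1}\eta_0$ span $V_\alpha^*$. So the forms $\mathbf f_1\wedge\mathbf f_2$ span $\wedge^2V_\alpha^*$, and $\beta_\alpha=0$. This holds for every $\alpha$, a contradiction.

*Step 2.* For large $m$ and each of the finitely many quadruples, choose $v_i,w_i\in\mathcal A^m$ with $v_i\xi_0=\xi_i$ and $w_i\eta_i=\eta_0$. This is done by padding with $a_0$. Let $\mathcal B$ consist of these words.

The quantity $\mathsf G(\eta_i,\xi)-\sigma(w_i,\xi)-\mathsf G(\eta_0,w_i\xi)$ does not depend on $\xi$. The $\alpha$-coordinate of its last term varies by $O(D_\alpha(w_iu))$ on $[u]$. By (5.1), $\sigma_\alpha(w_i,\cdot)$ varies by $O(D_\alpha(uv_j))$ on $[uv_j]$. Using (3.1), we get
$$b(\nabla(w_1,w_2;\xi,\xi'))=b(\Delta_u)+O(\vartheta^m|b|_u)$$
for $\xi\in[uv_1]$ and $\xi'\in[uv_2]$. This proves the lemma. ∎

**Corollary 5.2.** The Hessian $d^2P_\psi$ is positive definite, and $\mathcal L_{\psi+ib}$ has spectral radius less than $1$ for $b\ne0$.

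*Proof.* Otherwise take $b\neq0$ and $g$ as in (T2). For $w,w'\in\mathcal A^m$, the number $b(\nabla)$ is then within $O(\vartheta^m)$ of $2\pi\mathbb Z$. Fix a long word $u$. For every large $m$, Lemma 5.1 and (5.1) provide a value with $0<c_1|b|_u\le|b(\nabla)|\le1$. This is a contradiction. ∎

**Proof of Theorem A.** By Proposition 3.2(d) and (5.2), $\mathcal M=\{P=0\}$ near $\psi$. Corollary 5.2 gives the first assertion, with $\mathbf u$ a positive multiple of $-dP_\psi$. The map $\psi\mapsto\mathbb R_+\mathbf u_\psi$ is thus a local analytic diffeomorphism. By Birkhoff's theorem, $\mathbf u\in\mathcal K$. Since the map is open, $\mathbf u\in\operatorname{int}\mathcal K$.

Let $\Gamma$ be relatively Anosov. By Quint's duality (see [KOZ, §1.2]), the forms of exponent at most $1$ are those dominating the growth indicator. So $\{\psi\in E^*:\delta_\psi(\Gamma)\le1\}$ is closed, convex and contained in the dual cone of $\mathcal K$.

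For $x\in\operatorname{int}\mathcal K$, the function $\psi\mapsto\psi(x)$ is proper on this set and attains its minimum. By scaling, a minimizer lies on $\mathcal M$. The minimizers are exactly the points where $x$ is a positive multiple of $\mathbf u_\psi$. Positive curvature makes the minimizer unique, so the map is bijective. For $\pi=\mathrm{id}$, the minimum is the value of the growth indicator at $x$, which is therefore analytic. ∎

### 5.2 The Dolgopyat estimate

For $u\in S$ put $f_{u,z}=e^{-z(\sigma(u,\cdot)-\kappa(u))}$.

**Proposition 5.3.** For every $\tau>0$ there are $\epsilon,c,C>0$ such that
$$\|\mathcal L_z^nf_{u,z}\|_\infty\le C(1+|z|)^Ce^{-cn}$$
for all $n$ and $u$, whenever $|\operatorname{Re}z-\psi|\le\epsilon$ and $|\operatorname{Im}z|\ge\tau$.

*Proof.* First let $z=\psi+ib$ with $|b|$ large. Take $\phi$ and $\mu$ from (T1) at $\psi$, and put
$$p_w(\xi)=e^{-\psi(\sigma(w,\xi))}\frac{\phi(w\xi)}{\phi(\xi)},\qquad g_w=p_we^{-ib(\sigma(w,\cdot))},\qquad L_bf=\phi^{-1}\mathcal L_{\psi+ib}(\phi f).$$
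Then $L_b^nf(\xi)=\sum_{w\in\mathcal A^n}g_w(\xi)f(w\xi)$ and $\sum_{\mathcal A^n}p_w=1$. Define the adapted scale
$$D(u)=\bar D(u)+|b|_u,\qquad D(\xi,\xi')=D(\xi\wedge\xi').$$
By (5.1) and the limit formula for $\phi$, there is $C_0\ge1$, independent of $b$ and $w$, such that
$$p_w(\xi')\le C_0p_w(\xi),\qquad |g_w(\xi)-g_w(\xi')|\le C_0D(\xi,\xi')p_w(\xi),\qquad |b(\nabla)|\le C_0D(\xi,\xi').$$

*Step 1: a maximal function.* Define
$$H_f(\xi)=\max\Big\{|f(\xi)|,\ \sup_{\xi'\ne\xi}\frac{|f(\xi)-f(\xi')|}{4C_0D(\xi,\xi')}\Big\}.$$
This function is lower semicontinuous. We only consider $f$ for which it is bounded. The preceding bounds and (3.1) give
$$|L_b^mf(\xi)-L_b^mf(\xi')|\le(C_0+4C_0^2\vartheta^m)\,D(\xi,\xi')\,L_0^mH_f(\xi).$$
Fix $m$ so large that Lemma 5.1 applies and $1000C_0\vartheta^m\le\min(1,c_1)$. Then
$$H_{L_b^mf}\le\max\{|L_b^mf|,\ \tfrac12L_0^mH_f\}.\tag{5.4}$$

Put $\epsilon_0=1/(2C_0)$. Let $\epsilon_1\in(0,\epsilon_0)$ be a constant, independent of $b$, to be chosen in Step 3. Call $u$ *good* if $\epsilon_1\le D(u)\le\epsilon_0$. As $|b|\to\infty$, good words leave every finite set, so $\bar D(u)\to0$. Hence, for large $|b|$, every good $u$ satisfies $u\notin S_0$ and $|b|_u\ge D(u)/2$.

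*Step 2: cancellation.* We claim that there is $\epsilon_2\in(0,\frac12)$, independent of $f$ and $b$, such that each good $u$ admits $v\in\mathcal B$ with
$$|L_b^mf|^2\le(1-\epsilon_2)L_0^m(H_f^2)\quad\text{on }[uv].\tag{5.5}$$

Take $w,w',v,v'$ from Lemma 5.1. Suppose that (5.5) fails at some $\xi\in[uv]$ and at some $\xi'\in[uv']$. For $a\in\mathcal A^m$ put $Z_a=e^{-ib(\sigma(a,\xi))}f(a\xi)$. Put also $Z=L_b^mf(\xi)$ and $J^2=L_0^m(H_f^2)(\xi)$. Then
$$\sum_ap_a(\xi)\big(|Z_a-Z|^2+H_f(a\xi)^2-|Z_a|^2\big)=J^2-|Z|^2<\epsilon_2J^2.$$
The weights $p_a$ with $a\in\mathcal B$ are bounded below. So, for small $\epsilon_2$ and $a\in\{w,w'\}$,
$$0<H_f(a\xi)\le2|f(a\xi)|,\qquad \arg(Z_a/Z)=O(\sqrt{\epsilon_2}).$$
The same holds at $\xi'$. By the definition of $H_f$,
$$|f(a\xi')/f(a\xi)-1|\le8C_0\vartheta^mD(u).$$
Comparing the four arguments gives
$$\operatorname{dist}(b(\nabla),2\pi\mathbb Z)\le32C_0\vartheta^mD(u)+O(\sqrt{\epsilon_2}).$$
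On the other hand, $c_1D(u)/2\le|b(\nabla)|\le1$. Since $D(u)\ge\epsilon_1$, these bounds are incompatible for small $\epsilon_2$. This proves the claim.

Let $f_j=L_b^{jm}f$. Let $v_j(u)$ be the word given by (5.5) for $f_{j-1}$, and put $W_j=\bigcup_{u\text{ good}}[uv_j(u)]$. By (5.4), (5.5) and Cauchy–Schwarz,
$$H_{f_j}^2\le(1-\epsilon_21_{W_j})\,L_0^m(H_{f_{j-1}}^2).$$
Write a $\mu$-random point as $w_0w_1\cdots$, with blocks $w_j\in\mathcal A^m$. Since $L_0$ is dual to the shift,
$$\int H_{f_k}^2\,d\mu\le\|H_f\|_\infty^2\ \mathbb E\,(1-\epsilon_2)^{N_k},\qquad N_k=\#\{1\le j\le k:w_jw_{j+1}\cdots\in W_j\}.\tag{5.6}$$

*Step 3: cancellation is frequent.* Given the earlier blocks, the probability that $w_j=v$ is comparable to $e^{-\ell(v)}$. In particular it is at least some $p_*>0$ for $v\in\mathcal B$. By Proposition 4.2, $|w_j|$ has a uniformly bounded conditional exponential moment.

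Let $k\ge C\log|b|$ with $C$ large, and put $u_{j,i}=w_j\cdots w_{i-1}$. For $k/2\le i\le k$, let $j(i)$ be the largest $j\le i$ with $D(u_{j,i})\le\epsilon_0$. By (3.1) it exists, and $1\le j(i)<i$. It is determined by $w_0,\dots,w_{i-1}$. By (2.1), for $j=j(i)$,
$$\epsilon_0e^{-C_1|w_j|}\le D(u_{j,i})\le\epsilon_0.$$
Since $D(u_{j,i+1})\le\vartheta D(u_{j,i})$, each $j$ equals $j(i)$ for at most $C_2|w_j|$ values of $i$. Here $C_1$ and $C_2$ do not depend on $b$ or $\epsilon_1$.

Call $i$ *active* if $|w_{j(i)}|\le R$. The number of inactive $i$ is at most
$$C_2\sum_{j\le k}|w_j|1_{\{|w_j|>R\}}.$$
For a fixed small $c$, the conditional expectation of $\exp(c|w_j|1_{\{|w_j|>R\}})$ tends to $1$ uniformly as $R\to\infty$. By Markov's inequality we can therefore fix $R$ so that, outside an event of probability $O(e^{-c'k})$, at least $k/4$ indices are active. Set $\epsilon_1=\epsilon_0e^{-C_1R}$.

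If $i$ is active and $j=j(i)$, then $u_{j,i}$ is good. Call $i$ a *success* if moreover $w_i=v_j(u_{j,i})$. Each active index is a success with conditional probability at least $p_*$. By Azuma's inequality, there are at least $p_*k/8$ successes outside an event of exponentially small probability.

A success gives $w_jw_{j+1}\cdots\in W_j$, and each $j$ accounts for at most $C_2R$ successes. So $N_k\gg k$ outside such an event. By (5.6), $\int|f_k|\,d\mu\ll e^{-ck}\|H_f\|_\infty$ for $k\ge C\log|b|$. Hence for every $k$,
$$\int|f_k|\,d\mu\ll|b|^Ce^{-ck}\|H_f\|_\infty.$$

*Step 4: the sup norm.* Take $f=f_{u,\psi+ib}/\phi$, for which $\|H_f\|_\infty\ll1$. By (5.4), every $f_k$ has Lipschitz norm $O(|b|)$. With $k=\lfloor n/2m\rfloor$, the spectral gap of $L_0$ gives
$$|L_b^nf|\le L_0^{n-km}|f_k|\le\int|f_k|\,d\mu+O(|b|e^{-cn})\ll|b|^Ce^{-c'n}.$$
For $b$ in a compact subset of $E^*\setminus\{0\}$, exponential decay follows from Corollary 5.2 and compactness. This proves the estimate for $\operatorname{Re}z=\psi$ and $|\operatorname{Im}z|\ge\tau/2$.

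*Step 5: a tube.* Throughout the tube we have the trivial bound $\|\mathcal L_z^nf_{u,z}\|_\infty\ll e^{Cn}$. Let $|b|\ge\tau$ and let $b'\in E^*$ be a unit vector. Consider $\mathcal L_z^nf_{u,z}(\xi)$ along $z=\psi+ib+\omega b'$, on a small half-disc $\{|\omega|<\tau',\ \operatorname{Re}\omega>0\}$.

Step 4 applies on the diameter, and the trivial bound applies on the arc. The harmonic measure of the arc tends to $0$ as $\omega\to0$. The two-constants theorem therefore gives the estimate for $0\le\omega\le\epsilon$, uniformly in $b,b',u,\xi$. ∎

## 6. The Dirichlet series

Write $z=s\psi+\zeta$ with $\zeta(\mathbf u)=0$, so that $z(t\mathbf u+y)=st+\zeta(y)$. Near $\psi$, the equation $P(z)=0$ has a holomorphic solution $s=s(\zeta)$. It satisfies $s(0)=1$ and $ds(0)=0$, and its Hessian at $0$ is positive definite. Let $Q$ be the dual quadratic form on $\ker\psi$.

For a Lipschitz function $F$ on $M^2$, put
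$$\mathcal Z_F(z)=\sum_{\gamma\in\Gamma}F(\gamma,\gamma^{-1})e^{-z(\kappa(\gamma))},\qquad \mathcal Z_\lambda(z)=\sum_{[\gamma]\in[\Gamma]}\psi(\lambda(\gamma))e^{-z(\lambda(\gamma))}.$$

**Proposition 6.1.** These series have the following continuations. The domains do not depend on $F$, and the bounds for $\mathcal Z_F$ are proportional to $\|F\|_{\rm Lip}$.

* (a) For each $\tau>0$, they are holomorphic and polynomially bounded on some set $\{|\operatorname{Re}z-\psi|<\epsilon,\ |\operatorname{Im}z|>\tau\}$.
* (b) Near $\psi$, up to adding bounded holomorphic functions,
$$\mathcal Z_F=\frac{\mathsf R_\zeta(F)}{s-s(\zeta)},\qquad\mathcal Z_\lambda=\frac1{s-s(\zeta)}.$$
Here $\mathsf R_\zeta$ is a holomorphic family of bounded linear functionals, and $\mathsf R_0(1)>0$.

*Proof. Step 1: weighted sums over words.* This is a two-ended form of Ruelle's telescoping argument. For $\Phi:S\to\mathbb C$ define
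$$\|\Phi\|=\sup|\Phi|+\sup\{\vartheta^{-k}|\Phi(uwv)-\Phi(uv)|:\ k\geq0,\ u,v\in\mathcal A^k,\ w\in S\}.$$
Let $\Phi_z$ be holomorphic in a tube, with $\|\Phi_z\|\ll1+|z|$. Put
$$Z_n(z)=\sum_{w\in\mathcal A^n}\Phi_z(w)e^{-z(\sigma(w,\xi_0))}.$$

For $u,v\in\mathcal A^k$ let $c_k(u,v)=\Phi_z(uv)-\Phi_z(u'v')$, where $u'$ omits the last letter of $u$ and $v'$ omits the first letter of $v$. Let $c_0=\Phi_z(e)$. Then $|c_k|\ll\vartheta^k\|\Phi_z\|$. Telescoping gives
$$Z_n(z)=\sum_{k\le n/4}\ \sum_{u,v\in\mathcal A^k}c_k(u,v)\,e^{-z(\kappa(u)+\sigma(v,\xi_0))}\,\mathcal L_z^{n-2k}f_{u,z}(v\xi_0)+O\big(\|\Phi_z\|\vartheta^{n/4}e^{nP(\operatorname{Re}z)}\big).$$
The moduli of the exponential factors sum over $u,v$ to $O(e^{2kP(\operatorname{Re}z)})$. In a thin tube, $P(\operatorname{Re}z)$ is as small as we wish.

In the region of (a), Proposition 5.3 now gives $Z_n\ll(1+|z|)^Ce^{-cn}$. Near $\psi$, insert (T1). The $k$-th main term is $e^{nP(z)}A_k(z)$, where $A_k$ is holomorphic and $O(\vartheta^{k/2})$. So
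$$Z_n(z)=e^{nP(z)}A(z)+O(e^{-cn}),\qquad A=\sum_kA_k.\tag{6.1}$$

*Step 2: group elements.* Take
$$\Phi_z(w)=\sum_{p\in\mathcal P,\,q\in\mathcal Q}F(pwq,(pwq)^{-1})\,e^{-z(\kappa(pwq)-\sigma(w,\xi_0))}.$$
The vector in the exponent is $\kappa(p)+\kappa(q)+O(1)$. If $w=uw'v$ with $u,v\in\mathcal A^k$, the cocycle identity and (5.1) show that this vector equals
$$\kappa(q)+\sigma(p,u\xi_0)+\sigma(v,q)-\sigma(v,\xi_0)+O(\vartheta^k).$$
By Lemma 2.1(c), changing $w'$ moves $(pwq)^{\pm1}$ by $O(\vartheta^k)$. Since $\mathcal P$ and $\mathcal Q$ are thin, we get $\|\Phi_z\|\ll(1+|z|)\|F\|_{\rm Lip}$.

By the normal form, $\mathcal Z_F$ equals $\sum_nZ_n$ plus a sum over the thin set $\mathcal R$. By (5.2), $1-e^{P(z)}$ is $s-s(\zeta)$ times a nonvanishing holomorphic function. This proves (a) and (b) for $\mathcal Z_F$. For $F=1$ we have $Z_n(\psi)\gg1$, so $\mathsf R_0(1)>0$.

*Step 3: conjugacy classes.* Take $\Phi_z(w)=e^{-z(\lambda(w)-\sigma(w,\xi_0))}$. For $w=uw'v$ as above, (2.3) and (5.1) give
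$$\lambda(w)-\sigma(w,\xi_0)=\sigma(v,u\xi_0)-\sigma(v,\xi_0)+O(\vartheta^k).$$
So Step 1 applies to $Z_n=\sum_{\mathcal A^n}e^{-z(\lambda(w))}$.

In this case $A\equiv1$. To see this, let $z$ be real and let $Lf=e^{-P}\phi^{-1}\mathcal L_z(\phi f)$. For $n\ge k$, replace the periodic point of $w$ by $u\xi_0$, where $u$ is the $k$-letter prefix of $w$. This gives
$$e^{-nP}Z_n=(1+O(\vartheta^k))\sum_{u\in\mathcal A^k}L^n1_{[u]}(u\xi_0).$$
The summands are $O(\mu[u])$ and tend to $\mu[u]$. Letting $n\to\infty$ and then $k\to\infty$ gives $A(z)=1$.

By Proposition 3.2(c), the series $\sum_{[\Gamma]}e^{-z(\lambda(\gamma))}$ and $\sum_{n\ge1}Z_n/n$ differ only in three kinds of terms: classes with empty itinerary, words whose fixed pair is not in $U$, and proper powers.

The first two kinds sum absolutely in a tube, by (2.3), Lemma 4.1 and Proposition 4.2. For the third, positivity, (2.3) and (3.1) give $\psi(\lambda(w))\gg|w|$ on $S$. So in a thin tube the proper powers contribute $O(\sum_Se^{-3\ell/2})$, which is finite.

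The difference is thus bounded and holomorphic in a tube. Near $\psi$, (6.1) shows that $\sum Z_n/n$ equals $-\log(1-e^{P})$ plus a holomorphic function. Applying $-\partial_s$ and Cauchy's estimates finishes the proof. ∎

## 7. Counting and mixing

### 7.1 Inversion and the proof of Theorem B

Choose $\beta_0>0$ small, so that $\operatorname{Re}s(i\beta)\le1-c|\beta|^2$ for real $|\beta|\le\beta_0$. Put $z_\beta=s(i\beta)\psi+i\beta$. For an analytic amplitude $a$, define
$$\mathsf h_a(t\mathbf u+y)=(2\pi)^{1-r}\int_{|\beta|\le\beta_0}a(\beta)\,e^{ts(i\beta)+i\beta(y)}\,d\beta.$$
For $r=1$ this means $a(0)e^t$. Substituting $\beta=\beta'/\sqrt t$ and expanding gives, uniformly in $y$,
$$\mathsf h_a(t\mathbf u+y)=e^tt^{-\frac{r-1}2}\big(c_\psi a(0)e^{-Q(y)/2t}+O(t^{-1/2})\big),\qquad c_\psi>0.\tag{7.1}$$
For bounded $y$, Taylor expansion to all orders gives a complete asymptotic series with coefficients polynomial in $y$. Odd powers of $t^{-1/2}$ multiply odd polynomials in $\beta'$, so they integrate to zero.

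**Lemma 7.1.** Let $\Psi$ be a compactly supported Lipschitz function on $M^2\times E$. Put $\Psi_z=\int\Psi(\cdot,\cdot,x')e^{z(x')}dx'$ and $a(\beta)=\mathsf R_{i\beta}(\Psi_{z_\beta})$. Then, uniformly in $y$,
$$\sum_{\gamma\in\Gamma}\Psi(\gamma,\gamma^{-1},\kappa(\gamma)-x)=\mathsf h_a(x)+O(e^{(1-\epsilon)t}),$$
with $\epsilon$ independent of $\Psi$.

*Proof.* First suppose that $\Psi$ is mollified at scale $\tau\leq 1$ in the last variable. Then $\|\Psi_z\|_{\rm Lip}\ll_N(1+\tau|z|)^{-N}$ in the tube. By Fourier inversion, the sum equals
$$(2\pi)^{-r}\iint\mathcal Z_{\Psi_z}(z)\,e^{z(x)}\,d(\operatorname{Im}s)\,d\beta,\qquad z=s\psi+i\beta,$$
where $\operatorname{Re}s$ is slightly larger than $1$.

Choose $\epsilon'$ so that the two regions of Proposition 6.1 cover $|\operatorname{Re}s-1|\le\epsilon'$. Decrease $\beta_0$, once and for all, so that $|s(i\beta)-1|\le\epsilon'/2$ for $|\beta|\le\beta_0$.

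For $|\beta|\le\beta_0$, move the contour to $\operatorname{Re}s=1-\epsilon'$. The residues give $\mathsf h_a(x)$. For $|\beta|>\beta_0$, Proposition 6.1(a) lets us move it a fixed distance to the left of $1$ without meeting a pole. The remaining integrals are $O(\tau^{-C}e^{(1-\epsilon)t})$.

Applying this to a fixed bump function gives $\#\{\gamma:|\kappa(\gamma)-x|\le R\}\ll_Re^t$. So mollifying a Lipschitz $\Psi$ changes the sum by $O(\tau e^t)$. It changes $\mathsf h_a$ by $O(\tau e^t)$ as well. Take $\tau=e^{-ct}$ with $c$ small. ∎

**Proof of Theorem B.** Let $\mathsf h_\kappa$ and $\mathsf h_\lambda$ be the functions $\mathsf h_a$ for $a(\beta)=\mathsf R_{i\beta}(1)$ and $a=1$ respectively. Their asymptotics were established in and after (7.1).

For a test function $\varphi$ on $E$ alone, the main term in Lemma 7.1 is $\int\varphi(x')\mathsf h_\kappa(x+x')\,dx'$. The same contour argument applies to $\mathcal Z_\lambda$, with $\mathsf h_\lambda$. There we use $\varphi(x')/\psi(x+x')$ to remove the weight $\psi(\lambda(\gamma))$.

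Bound $1_{X-x}$ above and below by functions that are smooth at scale $\tau$ and agree with it outside the $\tau$-neighbourhood of the boundary. Since $X$ is convex, that neighbourhood has volume $O_R(\tau)$. Both densities are $O(e^t)$ there. The total error is $O(\tau e^t+\tau^{-C}e^{(1-\epsilon)t})$, and we again take $\tau=e^{-ct}$. ∎

### 7.2 Proof of Theorem C

Since $\mathsf R_0(1)>0$, the series $\sum_\Gamma e^{-\ell}$ diverges. For a transverse group of divergence type, the Patterson–Sullivan probability on $\Lambda$ is unique [CZZ1]. So there is a unique probability $\nu$ with $\nu(gY)=\int_Ye^{-\psi(\sigma(g,\cdot))}d\nu$ for all $g$ and all Borel sets $Y$. Let $\nu^*$ be the corresponding measure for $\psi\circ\pi\circ\iota$.

The group acts on $\Lambda^{(2)}\times E$ by $g(\eta,\xi,v)=(g\eta,g\xi,v+\sigma(g,\xi))$. The measure $\mathsf m$ is induced by the invariant measure
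$$e^{-\psi(\mathsf G(\eta,\xi))}\,d\nu^*(\eta)\,d\nu(\xi)\,dv.$$

*The residue.* We have $\mathsf R_0(F)=\lim_{s\downarrow1}(s-1)\mathcal Z_F(s\psi)$, so $\mathsf R_0$ is a finite positive measure on $\Lambda^2$. The substitutions $\gamma\mapsto g\gamma$ and $\gamma\mapsto\gamma g^{-1}$ show that it transforms like $\nu$ in the first variable alone, and like $\nu^*$ in the second alone. By uniqueness,
$$\mathsf R_0=\mathsf R_0(1)\,\nu\otimes\nu^*.\tag{7.2}$$

*A dichotomy.* Suppose that $\gamma_n\to\infty$, and that $(\eta_n,\gamma_n\xi_n)$ and $(\gamma_n^{-1}\eta_n,\xi_n)$ stay in a compact subset of $\Lambda^{(2)}$. By Lemma 2.1, one of the following holds along a subsequence.

1. The distance $d(\gamma_n^{-1},\xi_n)$ is bounded below. Then $d(\gamma_n,\eta_n)$ is bounded below too, and $\sigma(\gamma_n,\xi_n)=\kappa(\gamma_n)+O(1)$.
2. We have $d(\gamma_n^{-1},\xi_n)\to0$. Then $d(\gamma_n,\eta_n)\to0$, so $d(\gamma_n,\gamma_n\xi_n)$ is bounded below, and $\sigma(\gamma_n,\xi_n)=-\kappa(\gamma_n^{-1})+O(1)$.

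In these two cases $\psi(\sigma(\gamma_n,\xi_n))$ tends to $+\infty$ and $-\infty$ respectively. In particular, the action is proper.

*Unfolding.* Write $F_i=\sum_\gamma f_i\circ\gamma$, with $f_i$ Lipschitz and compactly supported on $\Lambda^{(2)}\times E$. Unfolding and replacing $\xi$ by $\gamma\xi$ gives
$$\operatorname{Cor}(x)=\sum_\gamma\int e^{-\psi(\sigma(\gamma,\xi)+\mathsf G(\eta,\gamma\xi))}f_1(\eta,\gamma\xi,v)\,f_2(\gamma^{-1}\eta,\xi,v+x-\sigma(\gamma,\xi))\,d\nu^*(\eta)\,d\nu(\xi)\,dv.$$
For large $t$, the dichotomy shows that wherever the integrand is nonzero,
$$d(\gamma^{-1},\xi)\ge c,\qquad d(\gamma,\eta)\ge c,\qquad|\kappa(\gamma)-x|\le C.\tag{7.3}$$

For each $\gamma$, choose $\xi',\eta'\in\{x^-,x^+\}$ as far as possible from $\gamma^{-1}$ and $\gamma$ respectively. Put $p=\gamma\xi'$ and $q=\gamma^{-1}\eta'$. Under (7.3), the points $\gamma$ and $\gamma\xi$ are within $O(\bar D(\gamma))$ of $p$. The points $\gamma^{-1}$ and $\gamma^{-1}\eta$ are within $O(\bar D(\gamma))$ of $q$.

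Moreover, $\rho_\alpha(\gamma)/\|\rho_\alpha(\gamma)\|$ is within $D_\alpha(\gamma)$ of a rank-one map, and $\mathbf f_q$ is proportional to $\mathbf f_{\eta'}\rho_\alpha(\gamma)$. Hence
$$\sigma(\gamma,\xi)=\kappa(\gamma)+\mathsf G(q,\xi)+O(\bar D(\gamma)).$$

For $p,q\in\Lambda$ define
$$\Psi(p,q,x')=\int e^{-\psi(x'+\mathsf G(q,\xi)+\mathsf G(\eta,p))}f_1(\eta,p,v)\,f_2(q,\xi,v-x'-\mathsf G(q,\xi))\,d\nu^*(\eta)\,d\nu(\xi)\,dv.$$
This function is Lipschitz and compactly supported. Extend it to such a function on $M^2\times E$. At $x'=\kappa(\gamma)-x$, its integrand also vanishes unless (7.3) holds. Comparing integrands gives
$$e^t\operatorname{Cor}(x)=\sum_\gamma\Psi(\gamma,\gamma^{-1},\kappa(\gamma)-x)+O\Big(\sum_{|\kappa(\gamma)-x|\le C}\bar D(\gamma)\Big).$$

*The error.* If $\gamma$ has middle word $w$ in its normal form, then $\bar D(\gamma)\ll\vartheta^{n(w)}$. The sets $\mathcal P,\mathcal Q,\mathcal R$ are thin, and $\vartheta e^{P(s\psi)}<1$ for $s$ near $1$. So $\sum_\gamma\bar D(\gamma)e^{-s\ell(\gamma)}<\infty$ for some $s<1$, and the error is $O(e^{st})$.

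*Conclusion.* Lemma 7.1 gives $\operatorname{Cor}(x)=e^{-t}\mathsf h_a(x)+O(e^{-\epsilon t})$. By (7.2) and Fubini's theorem,
$$a(0)=\mathsf R_0(1)\int\Psi(p,q,x')\,e^{\psi(x')}\,dx'\,d\nu(p)\,d\nu^*(q)=\mathsf R_0(1)\,\mathsf m(F_1)\,\mathsf m(F_2).$$
The Gaussian asymptotic and the expansion follow from those of $\mathsf h_a$.

For $r=1$ we obtain $\operatorname{Cor}(t\mathbf u)=c\,\mathsf m(F_1)\mathsf m(F_2)+O(e^{-\epsilon t})$ with $c>0$. By the mean ergodic theorem, the projection of $F_2$ onto the invariant vectors of $L^2(\mathsf m)$ is the constant $c\,\mathsf m(F_2)$. Hence $\mathsf m$ is finite and $c=1/\mathsf m(\Omega)$. ∎

### 7.3 Proof of Corollary D

For part 1, the product representation is relatively Anosov, and it is Zariski dense by Goursat's lemma. Take $\pi=(\phi_1,\dots,\phi_r)$. By Theorem A, $(m_i)=H\mathbf u_\psi$ for some $\psi\in\mathcal M$ and $H>0$. Apply Theorem B to the box $X=t(m_i)+\prod_i[0,\epsilon_i]$. The power saving makes the error negligible even for $\epsilon_i\ge e^{-\epsilon t}$, when $\epsilon$ is small.

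For parts 2 and 3, take $r=1$ and use Lemma 2.2. The counting formulas follow by summing Theorem B over unit intervals. Exponential mixing is Theorem C. ∎
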